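\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\db}{\bar\partial}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\dist}{\mathop{\rm dist}}

\begin{document}

\title{On global Birkhoff coordinates for the Davey--Stewartson II equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
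\maketitle

\begin{abstract}
We construct real analytic Birkhoff coordinates for the defocusing Davey--Stewartson II equation on the whole scaling critical space $L^2$ of any flat two-torus. The actions are the areas of the real ovals of a spectral curve of infinite genus. As a consequence, the equation has a global flow by real analytic maps of $H^s$ exactly when $s\ge0$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many classical integrable systems are solved by means of a closed Riemann surface. The actions are periods of a meromorphic differential, and the angles come from the Abel map, which is built from the normalized holomorphic differentials. For the KdV and nonlinear Schr\"odinger (NLS) equations on the circle the surface has infinite genus, but it is hyperelliptic and the same scheme can be carried out. It gives global Birkhoff coordinates for KdV \cite{KP} and for the defocusing NLS equation \cite{GK}. Kappeler and Topalov \cite{KT1} constructed the normalized differentials for non-self-adjoint Zakharov--Shabat operators, and used them in \cite{KT2} to obtain such coordinates near generic tori of the focusing NLS equation.

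In two space dimensions this scheme meets serious obstacles. The spectral curve is in general not hyperelliptic, and there is no discriminant. Moreover, for the two-dimensional analogue of the Zakharov--Shabat operator the space $L^2$ is scaling critical. Bloch functions need not be bounded, so the divisor entering the Abel map cannot be defined by evaluating them at a point. We show that global analytic Birkhoff coordinates exist nevertheless. Our construction needs the complex curve only for small smooth potentials, and uses no normalized differentials.

Let $\T$ be the quotient of $\C$ by an arbitrary lattice, $\partial=\partial_z$, and $\db=\partial_{\bar z}$. Denote by $\av{f}$ the mean value of $f$ over $\T$, by $\|\cdot\|_p$ the corresponding $L^p$-norm, and put $\|\cdot\|:=\|\cdot\|_2$ and $H^s:=H^s(\T,\C)$. The characters of $\T$ are the functions $e_n(z):=e^{n\bar z-\bar nz}$, where $n$ runs through a lattice $\La\subseteq\C$. Thus
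\[
\db e_n=ne_n,\qquad \partial e_n=-\bar ne_n,\qquad u=\sum_{n\in\La}\hat u_ne_{-n},\quad \hat u_n:=\av{ue_n}.
\]
Let $\db^{-1}e_n:=e_n/n$ for $n\ne0$, $\db^{-1}1:=0$, and $S:=\partial\db^{-1}$. The defocusing Davey--Stewartson II equation is
\begin{equation}\label{DS}
i\partial_tu+(\partial^2+\db^2)u=4u\re S(|u|^2).
\end{equation}
Equip $L^2$ with the symplectic form $\Omega(g,h):=2\im\av{g\bar h}$. The Hamiltonian vector field $X_F=i\partial_{\bar u}F$ of a real function $F$ is defined by $dF=\Omega(X_F,\cdot)$, and $\{F,G\}:=dF\,X_G$. Then \eqref{DS} has the Hamiltonian
\[
\HH(u):=2\re\big\langle u\,\partial^2\bar u-|u|^2S(|u|^2)\big\rangle,\qquad u\in H^1 .
\]
Let $\h^s$ be the space of sequences with $\sum_{n\in\La}(1+|n|)^{2s}|\zeta_n|^2<\infty$. We give $\h^0=\ell^2$ the symplectic form that corresponds to $\Omega$ under $u\mapsto\hat u$.

Our first result reduces the construction of global coordinates to identities near the origin.

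\begin{Th}\label{th:criterion}
Let $I=(I_n)_{n\in\La}:L^2\to\ell^1(\La,\R)$ be real analytic and invariant under the translations of $\T$. Assume that each $I_n$ is sequentially weakly continuous and that $I_n(u)=|\hat u_n|^2+O(\|u\|^3)$ as $u\to0$. Assume further that for some $\sigma\ge0$ and all $m,n\in\La$ the following holds on a neighborhood of zero in $H^\sigma$, which may depend on $m$ and $n$:
\begin{itemize}
\item[(a)] $\sum_{l\in\La}I_l(u)=\|u\|^2$;
\item[(b)] $\{I_n,I_m\}(u)=0$;
\item[(c)] the trajectory of $X_{I_m}$ starting at $u$ returns to $u$ at time $2\pi$.
\end{itemize}
Then there is a real analytic symplectic diffeomorphism $\Phi:L^2\to\ell^2$ with $\Phi(u)=\hat u+O(\|u\|^2)$ and $I_n=|\Phi_n|^2$ for all $n$. For any $s\ge0$ it restricts to a real analytic diffeomorphism $H^s\to\h^s$.
\end{Th}

We apply this theorem to the following functions. For $u\in L^2$, $n\in\La$, and $c$ on the unit circle $S^1$, consider the equation
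\begin{equation}\label{oval}
\db f+\beta=c\,ue_n\,e^{\bar f-f},\qquad f\in H^1,\quad\av f=0,\quad\beta\in\C .
\end{equation}
We will see that it has exactly one solution. Put $k_n(c,u):=n+\beta$. Then $\psi=c^{-1/2}\exp(\bar k_nz+\beta\bar z+f)$ is a Bloch solution with real multipliers of $\db\psi=u\bar\psi$, the real form of the Dirac system associated with \eqref{DS}. The loop $c\mapsto k_n(c,u)$ is a Jordan curve or a point. We call it the {\em $n$-th oval} of the spectral curve and denote by $\pi I_n(u)$ the signed area that it encloses. Our main result is the following.

\begin{Th}\label{th:main}
There is a real analytic symplectic diffeomorphism
\[
\Phi:L^2\to\ell^2,\qquad u\mapsto(\zeta_n)_{n\in\La},
\]
with $\Phi(u)=\hat u+O(\|u\|^2)$ and the following properties.
\begin{itemize}
\item[(i)] For any $u\in L^2$, $|\zeta_n|^2=I_n(u)$ for all $n$, and $\sum_n|\zeta_n|^2=\|u\|^2$.
\item[(ii)] For any $s\ge0$, $\Phi:H^s\to\h^s$ is a real analytic diffeomorphism.
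\item[(iii)] There is a real analytic function $\HH^*:L^2\to\R$, depending only on the actions $(I_n)_{n\in\La}$, such that on $H^1$
\begin{equation}\label{normalform}
\HH=\sum_{n\in\La}2\re(n^2)\,I_n+\HH^* .
\end{equation}
\end{itemize}
\end{Th}

Since $\HH^*$ is analytic on all of $L^2$, Theorem~\ref{th:main} solves the Cauchy problem at the critical regularity.

\begin{Th}\label{th:flow}
Equation \eqref{DS} has a global flow $U_t$ on $C^\infty(\T)$. For any $s\ge0$ it extends uniquely to a continuous flow $\R\times H^s\to H^s$. Each $U_t$ is a real analytic symplectic diffeomorphism of $H^s$, and each trajectory is almost periodic in $H^s$. For $s<0$ and small $t\ne0$, $U_t$ has no continuous extension to $H^s$.
\end{Th}

\begin{Rem}
For $s\ge1/3$ the trajectories solve \eqref{DS} in the sense of distributions. For $0\le s<1/3$ we claim only that they are the limits of smooth solutions.
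\end{Rem}

\noindent{\em Applications:} Theorem~\ref{th:main} has several immediate spectral consequences. Every summable nonnegative sequence is the sequence of areas of the ovals of some $u\in L^2$. The potentials with given areas form a compact torus, with one circle for each oval that is not a point. A potential lies in $H^s$ iff $\sum|n|^{2s}I_n<\infty$. The potentials with finitely many nonzero areas are smooth and dense in every $H^s$, $s\ge0$, and their trajectories are quasi-periodic.

\medskip

\noindent{\em Related results:} (1) On the plane, the scattering transform for \eqref{DS} was studied by Beals and Coifman \cite{BC}, Brown \cite{Br}, and Perry \cite{Pe}, among others. Nachman, Regev, and Tataru \cite{NRT} proved that it is a norm preserving $C^1$ symplectomorphism of $L^2(\R^2)$ and deduced global well-posedness there. Theorem~\ref{th:main} is a periodic counterpart of their theorem, and Lemma~\ref{lem:hedberg} below is a periodic version of their estimate for fractional integrals.

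\vspace{0.2cm}

(2) On the square torus, Godet \cite{Go} obtained local well-posedness for the Davey--Stewartson system in $H^s$ for $1/2<s<1$. For the cubic equation with the same linear part, Wang \cite{Wa} showed that $s=1/2$ is the threshold for a smooth flow map. For the usual cubic NLS equation on the two-torus the flow map is not smooth on $L^2$, even near zero \cite{Ki}. The analyticity in Theorem~\ref{th:flow} is thus a special feature of \eqref{DS}. We know of no earlier construction of Birkhoff coordinates for \eqref{DS} on a torus, and of no well-posedness result for it in $L^2(\T)$.

\vspace{0.2cm}

(3) The description of a two-dimensional spectral curve by sheets and handles goes back to Krichever \cite{Kr} and to Feldman, Kn\"orrer, and Trubowitz \cite{FKT}, who applied it to the KP equation. For Dirac operators see \cite{Ta}, \cite{Sch}, and \cite{GS}. Actions were written as period integrals by Flaschka and McLaughlin \cite{FM}. Our choice of actions was suggested by the theorem of Kenyon and Okounkov \cite{KO} that areas of ovals serve as coordinates for the spectral curves of dimer models. Section~\ref{sec:period} uses the infinitesimal Darboux transformations studied by Grinevich and Taimanov \cite{GT}.

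\vspace{0.2cm}

(4) Local Birkhoff coordinates were derived from commuting integrals and torus actions by Vey \cite{Vey}, Eliasson \cite{El}, and Zung \cite{Zu}, and in infinite dimensions by Kuksin and Perelman \cite{KuP}. We also average over a torus. The global conclusion of Theorem~\ref{th:criterion} comes from averaging the radial vector field and applying Poincar\'e's linearization to the result.

\medskip

\noindent{\em Organization:} Section~\ref{sec:prelim} contains three auxiliary lemmas, and Section~\ref{sec:criterion} the proof of Theorem~\ref{th:criterion}. In Section~\ref{sec:outline} we reduce Theorem~\ref{th:main} to four propositions, which are proved in Sections~\ref{sec:ovals}--\ref{sec:period}. Theorem~\ref{th:flow} is proved in Section~\ref{sec:flow}.

\section{Preliminaries}\label{sec:prelim}

\noindent{\em Analytic maps:} We identify $L^2$ with the real subspace $\{v=\bar u\}$ of $L^2_c:=\{(u,v)\in L^2\times L^2\}$, and similarly for $H^s$. A map on $L^2$ is real analytic if it extends holomorphically to a ball in $L^2_c$ around each point of $L^2$. These extensions agree on overlaps. A locally bounded map into $H^s$ or $\ell^p$, $1\le p\le\infty$, is holomorphic as soon as its Fourier coefficients, respectively its components, are holomorphic. In particular, a series of holomorphic functions is holomorphic if the sum of their absolute values is locally bounded.

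The following lemma, of nonlinear interpolation type, allows us to work in $L^2$ only.

\begin{Lemma}\label{lem:reg}
If $G:L^2\to L^2$ is real analytic and commutes with translations, then $G:H^s\to H^s$ is real analytic for any $s\ge0$.
\end{Lemma}
\noindent{\em Proof.} Let $s>0$ and $u_0\in H^s$. Choose a ball $\W_r\subseteq L^2_c$ of radius $r$ around $u_0$ on which $G$ is holomorphic, bounded, and Lipschitz. On trigonometric polynomials the translation $\tau_y$, $y\in\R^2$, is defined for all $y\in\C^2$. There is $\eta>0$ such that $\tau_yp\in\W_r$ whenever $p\in\W_{r/2}$ has frequencies $|n|\le N$, $N\ge1$, and $|y|\le\eta/N$. By analytic continuation, first in $p$ and then in $y$, the identity $G(\tau_yp)=\tau_yG(p)$ holds there for each Fourier coefficient. Taking $y$ imaginary we get, for two such polynomials and any $\sigma\ge0$,
\begin{equation}\label{strip}
\|G(p)\|_{H^\sigma}\le C_\sigma N^\sigma,\qquad\|G(p)-G(p')\|_{H^\sigma}\le C_\sigma N^\sigma\|p-p'\| .
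\end{equation}
For $w\in\W_{r/4}$ let $w_j$ be its truncation to $|n|\le2^j$. There is $j_0$, independent of $w$, such that $w_j\in\W_{r/2}$ for $j\ge j_0$. Apply \eqref{strip} with $\sigma=0$ and $\sigma=s+1$ to the terms of
\[
G(w)=G(w_{j_0})+\sum_{j\ge j_0}\big(G(w_{j+1})-G(w_j)\big).
\]
A dyadic decomposition and Young's inequality give $\|G(w)\|_{H^s}\le C(1+\|w\|_{H^s})$. Thus $G$ is locally bounded in the complexification of $H^s$, and hence holomorphic.
\finishproof

\noindent{\em The operator $\db^{-1}$:} For $1<p<\infty$, $\db^{-1}$ and $\partial^{-1}$ map $L^p$ boundedly into $W^{1,p}$. We have $W^{1,4/3}\subseteq L^4$. Multiplication by $q\in L^2$ is compact from $W^{1,4/3}$ to $L^{4/3}$, as one sees by approximating $q$ with bounded functions. By Trudinger's inequality, $f\mapsto e^f$ maps bounded subsets of $H^1$ to bounded subsets of every $L^p$, $p<\infty$, and is continuous from $H^1$ to $W^{1,r}$ for $r<2$. The next lemma adapts an estimate of \cite[Section 2]{NRT}.

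\begin{Lemma}\label{lem:hedberg}
For any $u\in L^2$, $\ \sum_{n\in\La}\|\db^{-1}(ue_n)\|_4^4\le C\|u\|^4$.
\end{Lemma}
\noindent{\em Proof.} Let $P_t:=e^{t\partial\db}$. For any $t>0$ one has $\db^{-1}=\db^{-1}P_t-\int_0^t\partial P_{t'}\,dt'$. Denote by $\mathcal M$ the Hardy--Littlewood maximal operators on $\La$ and on periodic functions. Then
\[
|\db^{-1}P_t(ue_n)|\le\sum_{m\ne0}\frac{e^{-t|m|^2}}{|m|}|\hat u_{n-m}|\le Ct^{-1/2}(\mathcal M\hat u)_n,
\]
and $|\partial P_t(ue_n)|\le Ct^{-1/2}\mathcal Mu$. Optimizing in $t$ at each point gives $|\db^{-1}(ue_n)|^2\le C(\mathcal M\hat u)_n\,\mathcal Mu$. Square, integrate, sum over $n$, and use that $\mathcal M$ is bounded on $\ell^2$ and on $L^2$.
\finishproof

\noindent{\em Equations with a critical drift:} We need the following substitute for the maximum principle.

\begin{Lemma}\label{lem:drift}
Let $b\in L^2(\T,\R^2)$.
\begin{itemize}
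\item[(i)] If $h\in W^{2,4/3}$ is real and $\Delta h+b\cdot\nabla h=0$, then $h$ is constant.
\item[(ii)] If $g\in L^4$ is real, $\Delta g=\mathop{\rm div}(gb)$, and $\av g=0$, then $g=0$.
\end{itemize}
\end{Lemma}
\noindent{\em Proof.} Let $Q:=\Delta+b\cdot\nabla:W^{2,4/3}\to L^{4/3}$ and take smooth $b_j\to b$ in $L^2$. The diffusion $\Delta+b_j\cdot\nabla$ has a smooth positive invariant density $e^{w_j}$, which we normalize by $\av{w_j}=0$. Testing $\Delta e^{w_j}=\mathop{\rm div}(e^{w_j}b_j)$ with $e^{-w_j}$ gives $\|\nabla w_j\|\le\|b_j\|$. Along a subsequence $e^{w_j}\to e^w$ in $L^4$ with $w\in H^1$, and so $\av{e^wQh}=0$ for all $h\in W^{2,4/3}$. If $Qh=0$, then $Q(h^2)=2|\nabla h|^2$, and (i) follows. As $Q$ is Fredholm of index zero, the annihilator of its range is then spanned by the positive function $e^w$. This proves (ii).
\finishproof

\section{Proof of Theorem~\ref{th:criterion}}\label{sec:criterion}

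Throughout this section $I$ satisfies the assumptions of Theorem~\ref{th:criterion}. For $a\in\ell^\infty(\La,\R)$ let $X_a$ be the Hamiltonian vector field of $\sum a_nI_n$.

\begin{Lemma}\label{lem:proper}
The map $I$ is proper, the fields $X_a$ are complete, and (a), (b), (c) hold on all of $L^2$.
\end{Lemma}
\noindent{\em Proof.} An analytic function on $L^2$ that vanishes near zero in $H^\sigma$ vanishes on $H^\sigma$, and by density on $L^2$. Hence (a) and (b) hold everywhere. Suppose that $I(u_j)\to J$ in $\ell^1$. By (a), a subsequence of $(u_j)$ has a weak limit $u$. By weak continuity $I(u)=J$. Then (a) gives $\|u_j\|\to\|u\|$, so the subsequence converges in norm. Thus $I$ is proper. By (b), the trajectories of $X_a$ stay in the compact level sets of $I$, and therefore exist for all time. The time $2\pi$ map of $X_{I_m}$ is thus analytic on $L^2$, and (c) extends as well.
\finishproof

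Let $\A_a$ be the time one map of $X_a$. By (b), $a\mapsto\A_a$ is an action of the additive group $\ell^\infty$ by analytic symplectic diffeomorphisms. They preserve $I$ and hence fix zero.

\begin{Lemma}\label{lem:action}
This action descends to the compact group $\mathbb G:=(\R/2\pi\Z)^\La$. Each level set of $I$ has a neighborhood in $L^2_c$ on which all $\A_\theta$, $\theta\in\mathbb G$, are holomorphic and uniformly bounded, and on which $\A_\theta(w)$ is continuous in $(\theta,w)$.
\end{Lemma}
\noindent{\em Proof.} Fix a level set $K$ and a bound for $\|a\|_{\ell^\infty}$. As $K$ is compact, $I$ is holomorphic and bounded on the $r$-neighborhood of $K$ in $L^2_c$ for some $r>0$. By Cauchy's estimates, the fields $X_a$ are uniformly bounded and Lipschitz on the balls of radius $r/2$ centered on $K$. By Gronwall's inequality, the maps $\A_a$ are holomorphic, uniformly bounded, and uniformly Lipschitz on such balls of a smaller radius, and there
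\[
\|\A_{a'}(w)-\A_a(w)\|\le C\int_0^1\|X_{a'-a}(\A_{ta}w)\|\,dt .
\]
By Schur's theorem, every bounded operator from a Hilbert space to $\ell^1$ is compact. Applying this to $dI(w)$, we see that $X_{a'-a}(w)\to0$ in norm if $a'\to a$ boundedly and componentwise. By dominated convergence, $\A_a(w)$ is continuous for this type of convergence. By (c), $\A_a$ is the identity if $a$ has finite support and entries in $2\pi\Z$. By continuity the same is true for all bounded sequences with entries in $2\pi\Z$.
\finishproof

\begin{Lemma}\label{lem:liouville}
There is a real analytic vector field $Z$ on $L^2$, commuting with translations, such that $Z(u)=u+O(\|u\|^2)$, $\mathcal L_Z\Omega=2\Omega$, and $dI\,Z=2I$.
\end{Lemma}
\noindent{\em Proof.} The radial field $Z_0(u):=u$ satisfies $\mathcal L_{Z_0}\Omega=2\Omega$. Its pull-back by $\A_\theta$ is
\[
Z_\theta(u)=d\A_{-\theta}(\A_\theta u)\,\A_\theta u .
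\]
Since $\A_\theta$ is symplectic and fixes zero, $\mathcal L_{Z_\theta}\Omega=2\Omega$, $Z_\theta(0)=0$, and $dZ_\theta(0)=Id$. By Lemma~\ref{lem:action} and Cauchy's formula, near any point of $L^2$ the fields $Z_\theta$ are holomorphic, uniformly bounded, and pointwise continuous in $\theta$. Hence the Haar average $Z:=\int_{\mathbb G}Z_\theta\,d\theta$ is real analytic and has the same three properties. It commutes with translations because all $\A_\theta$ do.

The field $Z$ is invariant under $\mathbb G$, so $[Z,X_{I_n}]=0$. Applying $\mathcal L_Z$ to $dI_n=\Omega(X_{I_n},\cdot)$ we obtain $d(dI_n\,Z)=2\,dI_n$. As $dI_n\,Z$ and $I_n$ both vanish at zero, $dI_n\,Z=2I_n$.
\finishproof

\noindent{\em Proof of Theorem~\ref{th:criterion}.} Let $g_t$ be the flow of $Z$. By Lemma~\ref{lem:liouville} and (a),
\begin{equation}\label{scaling}
I(g_tu)=e^{2t}I(u),\qquad\|g_tu\|=e^t\|u\|,\qquad g_t^*\Omega=e^{2t}\Omega .
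\end{equation}
Since $I$ is proper, $g_t$ is defined on $L^2$ for all $t\in\R$. Put
\[
\Theta(u):=\lim_{t\to\infty}e^tg_{-t}(u).
\]
On a small ball around zero in $L^2_c$ one has $\|g_{-t}w\|\le e^{-3t/4}\|w\|$ for $t\ge0$, and hence $\|\partial_t(e^tg_{-t}w)\|\le Ce^{-t/2}\|w\|^2$. On this ball the limit is therefore uniform, $\Theta$ is holomorphic, and $\Theta(w)=w+O(\|w\|^2)$. By \eqref{scaling} every backward trajectory in $L^2$ enters the ball. Thus the limit exists on all of $L^2$, and
\[
\Theta=e^t\,\Theta\circ g_{-t}\qquad\forall t\in\R .
\]
Near zero, $\Theta$ is an analytic diffeomorphism, and it is symplectic because the maps $e^tg_{-t}$ are. The last identity then shows that $\Theta$ is injective on $L^2$ and is a local analytic symplectic diffeomorphism everywhere. Its image contains a ball around zero and is invariant under dilations, so $\Theta$ is onto. Moreover,
\[
I_n(u)=\lim_{t\to\infty}e^{2t}I_n(g_{-t}u)=\big|\widehat{\Theta(u)}_n\big|^2 .
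\]
Both $\Theta$ and $\Theta^{-1}$ commute with translations, so by Lemma~\ref{lem:reg} they are analytic on every $H^s$. The map $\Phi(u):=\widehat{\Theta(u)}$ has all the stated properties.
\finishproof

\section{Outline of proof of Theorem~\ref{th:main}}\label{sec:outline}

We have to verify the assumptions of Theorem~\ref{th:criterion} and to construct $\HH^*$. The first two steps concern arbitrary potentials in $L^2$. In Section~\ref{sec:ovals} we prove the following.

\begin{Prop}\label{prop:ovals}
For any $u\in L^2$, $n\in\La$, and $c\in S^1$, equation \eqref{oval} has a unique solution. Furthermore:
\begin{itemize}
\item[(i)] The loop $k_n(\cdot,u)$ is continuous and is either injective or constant. Its image has area zero.
\item[(ii)] If $u_j\to u$ weakly in $L^2$, then $k_n(\cdot,u_j)\to k_n(\cdot,u)$ uniformly.
\item[(iii)] If $k$ and $k'$ lie in the convex hulls of the $n$-th and the $m$-th oval, $n\ne m$, then $\re\frac{k-k'}{n-m}\ge\frac12$.
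\end{itemize}
\end{Prop}

Let $\mu_n$ be the signed measure on $\C$ whose density with respect to area is $1/\pi$ times the winding number of $k_n(\cdot,u)$. Then $I_n=\mu_n(\C)$. By (i), the winding number is bounded by one and does not change sign. By (i), (ii), and dominated convergence, $I_n$ is sequentially weakly continuous. A translation of $u$ only rotates the parameter $c$ of the oval, so $I_n$ is translation invariant. Define
\begin{equation}\label{Hstar}
\HH^*:=2\re\Big(\sum_{n\ne m}\iint\frac{\bar n-\bar m}{k-k'}\,d\mu_n(k)\,d\mu_m(k')+\sum_n\int(k-n)^2d\mu_n(k)\Big),
\end{equation}
where the first sum is over ordered pairs. The next proposition is proved in Section~\ref{sec:estimates}.

\begin{Prop}\label{prop:analytic}
The series \eqref{Hstar} converges absolutely, and the maps $I:L^2\to\ell^1$ and $\HH^*:L^2\to\R$ are real analytic. As $u\to0$, $I_n=|\hat u_n|^2+O(\|u\|^3)$ and
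\begin{equation}\label{quartic}
\HH^*=2\sum_{n\ne m}\re\Big(\frac{\bar n-\bar m}{n-m}\Big)|\hat u_n|^2|\hat u_m|^2+O(\|u\|^5).
\end{equation}
\end{Prop}

The remaining two steps concern small potentials. They are carried out in Sections~\ref{sec:curve} and~\ref{sec:period}.

\begin{Prop}\label{prop:trace}
If $u$ is sufficiently small in $H^7$, then $\sum|n|^2|I_n|<\infty$, $\sum I_n=\|u\|^2$, and \eqref{normalform} holds at $u$.
\end{Prop}

\begin{Prop}\label{prop:period}
Let $m\in\La$ and let $u(t)$ be a trajectory of $X_{I_m}$ with $u(0)$ sufficiently small in $H^7$. Then $u(t)$ exists and remains small in $H^7$ for $0\le t\le2\pi$, $\HH$ and all $I_n$ are constant along it, and $u(2\pi)=u(0)$.
\end{Prop}

\noindent{\em Proof of Theorem~\ref{th:main}.} By the four propositions, Theorem~\ref{th:criterion} applies with $\sigma=7$. This gives $\Phi$, (i), and (ii). By (ii), both sides of \eqref{normalform} are analytic on $H^1$. They agree near zero in $H^7$, and hence on $H^1$. By Propositions~\ref{prop:trace} and~\ref{prop:period}, $\{\HH^*,I_m\}$ vanishes near zero in $H^7$, and hence on $L^2$. Thus $\HH^*\circ\Phi^{-1}$ is invariant under the rotation of each coordinate $\zeta_m$. Being continuous, it depends only on the actions.
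\finishproof

\section{Proof of Proposition~\ref{prop:ovals}}\label{sec:ovals}

Fix $n$, put $q:=ue_n$, and consider the real linear equation
\begin{equation}\label{vekua}
(\db+\beta)\phi=q\bar\phi,\qquad\beta\in\C,\quad\phi\in W^{1,4/3}\setminus\{0\}.
\end{equation}
We start with a periodic form of the similarity principle \cite{Ve}.

\begin{Lemma}\label{lem:similarity}
Any solution of \eqref{vekua} has the form $\phi=a\,e_l\,e^f$, where $a\in\C\setminus\{0\}$ and, with $p:=q\bar\phi/\phi$,
\[
f=\db^{-1}p,\qquad l=\av p-\beta\in\La .
\]
On the set of solutions, $a$, $l$, and $f\in H^1$ depend continuously on $(q,\beta,\phi)$.
\end{Lemma}
\noindent{\em Proof.} Set $p:=0$ where $\phi=0$. Then $p\in L^2$, and $\phi e^{-f}$ is annihilated by $\db+\beta-\av p$. Hence it is a nonzero multiple of $e_l$. In particular $\phi\ne0$ almost everywhere. By dominated convergence, $p\in L^2$ depends continuously on $(q,\beta,\phi)$, and so do $f$, $l$, and $a$.
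\finishproof

Call a solution {\em principal} if $l=0$. This condition is open and closed on the set of solutions. The principal solutions are exactly the pairs $(\beta,ae^f)$ for which $(\beta,f)$ solves \eqref{oval} with $c=\bar a/a$.

\begin{Lemma}\label{lem:existence}
Equation \eqref{oval} has a unique solution, which is continuous in $c$ with values in $\C\times H^1$. Statement (ii) of Proposition~\ref{prop:ovals} holds, and $k_n(\cdot,u)$ is injective or constant.
\end{Lemma}
\noindent{\em Proof.} The map $f\mapsto\db^{-1}(cqe^{\bar f-f})$ is continuous on $L^2$, and its range is bounded in $H^1$ because $|e^{\bar f-f}|=1$. Schauder's theorem gives a fixed point, which solves \eqref{oval} with $\beta=\av{cqe^{\bar f-f}}$.

Given two solutions, put $g:=\im(f_1-f_2)$. Then $\db(f_1-f_2)+\beta_1-\beta_2=pg$ for some $p$ with $|p|\le2|q|$. Applying $\partial$ and taking imaginary parts we get $\Delta g=4\im\partial(pg)$. By Lemma~\ref{lem:drift}~(ii), $g=0$. Hence $\beta_1=\beta_2$ and $f_1=f_2$.

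Let $c_j\to c$ and $q_j\to q$ weakly. The solutions $f_j$ are bounded in $H^1$. Along a subsequence they converge almost everywhere, and we can pass to the limit in \eqref{oval}. By uniqueness $\beta_j\to\beta$ and $f_j\to f$ in $L^2$. This proves (ii). If $q_j=q$, the equation shows that $f_j\to f$ in $H^1$.

Finally, suppose that two different values of $c$ give the same $\beta$. The corresponding principal solutions $\phi,\phi'$ are linearly independent over $\R$. The path $\phi\cos\tau+\phi'\sin\tau$, $0\le\tau\le\pi$, therefore consists of principal solutions with this $\beta$. Along it $a$ moves continuously to $-a$, so $\bar a/a$ takes every value in $S^1$. Thus $k_n(\cdot,u)$ is constant.
\finishproof

We make no claim that $k_n(c,u)$ is analytic in $u$ for fixed $c$. Instead we change the parameter. A real analytic map $u\mapsto\beta_n(\cdot,u)\in C^1(\R/2\pi\Z,\C)$, defined on an open subset of $L^2$, is called a {\em parametrization} of the $n$-th oval if for each $u$
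\[
n+\beta_n(\tau,u)=k_n(c_u(\tau),u)
\]
with a continuous map $c_u:\R/2\pi\Z\to S^1$ of degree two.

\begin{Lemma}\label{lem:param}
The $n$-th oval has a parametrization near any $u_0\in L^2$.
\end{Lemma}
\noindent{\em Proof.} The linearization of \eqref{vekua} with respect to $(\beta,\phi)$ is a real Fredholm operator $\C\times W^{1,4/3}\to L^{4/3}$ of index two. We claim that it is onto. Otherwise there is $\chi\in L^4\setminus\{0\}$ such that $\re\av{\chi\,\cdot}$ annihilates its range, that is,
\[
(\db-\beta)\chi=-\bar q\bar\chi,\qquad\av{\phi\chi}=0 .
\]
Then $\chi\in W^{1,4/3}$, and Lemma~\ref{lem:similarity} applies to $\chi$ as well as to $\phi$. Hence $\phi\chi$ lies in $W^{1,4/3}$ and is nonzero almost everywhere. Write $\phi\chi=i\partial h$ with $h\in W^{2,4/3}$ and $\av h=0$. Since
\[
\tfrac i4\Delta h=\db(\phi\chi)=q\bar\phi\chi-\bar q\phi\bar\chi
\]
is purely imaginary, $h$ is real and $|\Delta h|\le4|q||\nabla h|$. By Lemma~\ref{lem:drift}~(i), $h$ is constant, a contradiction.

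The principal solutions for $u_0$ thus form a smooth surface $P\subseteq\C\times W^{1,4/3}$. By the two previous lemmas, $a:P\to\C\setminus\{0\}$ is a homeomorphism. Choose a smooth loop $\gamma$ in $P$ along which $a$ has winding number $-1$. Let $N$ be the Banach space of $C^1$ loops $\xi$ in $\C\times W^{1,4/3}$ such that $\xi(\tau)$ is orthogonal in $\C\times L^2$ to $T_{\gamma(\tau)}P$ for all $\tau$. The linearization of \eqref{vekua} along $\gamma$ maps $N$ isomorphically onto the space of $C^1$ loops in $L^{4/3}$. The analytic implicit function theorem gives loops of solutions $\gamma+\xi(u)$, $\xi(u)\in N$, that depend analytically on $u$ near $u_0$. By Lemma~\ref{lem:similarity} these solutions are principal, and $\bar a/a$ has degree two along each loop. Their first components form a parametrization.
\finishproof

\noindent{\em Proof of Proposition~\ref{prop:ovals}.} By Lemma~\ref{lem:param}, each oval is the image of a $C^1$ loop and so has area zero. It remains to prove (iii). By convexity we may take $k,k'$ on the ovals, and by (ii) we may assume that $u$ is smooth. Let $ae^f$ be a principal solution corresponding to $k$. Then $f$ is continuous, and
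\[
F_n:=\log a+f+\bar kz+(k-n)\bar z
\]
satisfies $\db F_n=u\,e^{\bar F_n-F_n}$ on $\C$. Define $F_m$ in the same way from $k'$. The difference $F:=F_n-F_m$ satisfies
\[
|\db F|\le2|u||F|,\qquad F=\overline{(k-k')}\,z+(k-k'-n+m)\bar z+O(1).
\]
By the first relation, on any disk $F$ is the product of a holomorphic function and the exponential of a continuous one. Hence $F$ cannot have winding number $-1$ on a large circle. By the second relation, $|k-k'-n+m|\le|k-k'|$. This is equivalent to (iii).
\finishproof

\section{Estimates of the ovals}\label{sec:estimates}

In this section we prove Proposition~\ref{prop:analytic}. For this we need parametrizations that are uniform in $n$. Fix $u_0\in L^2$ and a ball $\W\subseteq L^2_c$ of radius at most one around it. Constants may depend on $\|u_0\|$. Let $\nu:=\min\{|n|:n\in\La\setminus\{0\}\}$. For $(u,v)\in\W$ and $|\alpha|,|\beta|\le\nu/2$, consider the complexification of \eqref{vekua},
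\begin{equation}\label{local}
(\db+\beta)\phi_1=q\phi_2,\qquad(\partial+\alpha)\phi_2=\tilde q\phi_1,\qquad q:=ue_n,\quad\tilde q:=ve_{-n}.
\end{equation}
Let $R$ and $\tilde R$ be the inverses of $\db+\beta$ and $\partial+\alpha$ on functions of mean zero, extended by zero on constants. Each of $R$, $\tilde R$ and their transposes equals $\db^{-1}$ followed by an operator that is bounded on $L^4$, uniformly in $\alpha,\beta$. Put
\[
T:=\begin{pmatrix}0&Rq\\ \tilde R\tilde q&0\end{pmatrix},\qquad\delta_n:=\|\db^{-1}q\|_4+\|\db^{-1}\tilde q\|_4 .
\]
The norm of $T$ on $L^4\times L^4$ is at most $C(\|u\|+\|v\|)$.

\begin{Lemma}\label{lem:small}
For any $\eta>0$ one can shrink $\W$ and choose $N\ge0$ so that $\|T^2\|\le1/2$ and $\delta_n+|\hat u_n|+|\hat v_{-n}|\le\eta$ for $(u,v)\in\W$, $|n|\ge N$, and $|\alpha|,|\beta|\le\nu/2$. If $u_0=0$, one can take $N=0$.
\end{Lemma}
\noindent{\em Proof.} All these quantities are Lipschitz in $(u,v)$, uniformly in $n,\alpha,\beta$, and vanish at zero. It therefore suffices to show that they tend to zero as $|n|\to\infty$ when $u,v$ are trigonometric polynomials. This is clear for $\delta_n$. For $T^2$, bilinearity reduces the claim to the case where $u$ and $v$ are characters. Then each nonzero entry of $T^2$ is a fixed character times a Fourier multiplier with symbol $O\big((1+|l|)^{-1}(1+|l\pm n|)^{-1}\big)$, $l\in\La$. Its norm from $L^2$ to $H^{1/2}\subseteq L^4$ is $O(|n|^{-1/2})$.
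\finishproof

Let $|n|\ge N$. Writing $a=(a_1,a_2)$ for the mean of $\phi$, system \eqref{local} becomes $\phi=(1-T)^{-1}a$ together with $\beta a_1=\av{q\phi_2}$ and $\alpha a_2=\av{\tilde q\phi_1}$. We write the last two equations as
\begin{equation}\label{matrix}
Ma=0,\qquad M=\begin{pmatrix}\beta-A&-B\\-\tilde B&\alpha-\tilde A\end{pmatrix},
\end{equation}
where $A,\tilde A,B,\tilde B$ are holomorphic in $(\alpha,\beta,u,v)$. Since $\phi-a=(1-T)^{-1}Ta$,
\begin{equation}\label{close}
\|\phi-a\|_4\le C\delta_n|a| .
\end{equation}
For $a=(1,0)$ this bounds $A=\av{q\phi_2}$. For $a=(0,1)$ we have $\phi_2=1+\tilde R\tilde q\phi_1$, and so $B=\av q+\av{(\tilde R^tq)\,\tilde q\,\phi_1}$. Together with the symmetric statements this gives
\begin{equation}\label{AB}
|A|+|\tilde A|\le C\delta_n,\qquad|B-\hat u_n|+|\tilde B-\hat v_{-n}|\le C\delta_n^2 .
\end{equation}
If $\eta$ is small, Cauchy's estimates show that for $1/2\le|c|\le2$ the map
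\[
(\alpha,\beta)\mapsto(\tilde A+\tilde B/c,\ A+cB)
\]
is a contraction of the bidisk of radius $\nu/4$, with Lipschitz constant at most $1/2$. Its fixed point $\kappa_n(c)$ is the only point of this bidisk at which $(1,c)$ lies in the kernel of $M$. It is holomorphic in $(c,u,v)$, and by \eqref{AB}
\begin{equation}\label{speed}
|\partial_c\kappa_n|\le C\big(|\hat u_n|+|\hat v_{-n}|+\delta_n^2\big)\qquad\mbox{for }|c|=1 .
\end{equation}

\begin{Lemma}\label{lem:identify}
Let $\eta$ be small and $|n|\ge N$, and put $(\alpha_n(\tau),\beta_n(\tau)):=\kappa_n(e^{2i\tau})$. On $\W\cap L^2$ one has $\alpha_n=\bar\beta_n$, and $\beta_n$ is a parametrization of the $n$-th oval.
\end{Lemma}
\noindent{\em Proof.} Let $v=\bar u$, and let $\phi$ be the solution at $\kappa_n(e^{2i\tau})$ with mean $(e^{-i\tau},e^{i\tau})$. The map $(\alpha,\beta,\phi_1,\phi_2)\mapsto(\bar\beta,\bar\alpha,\bar\phi_2,\bar\phi_1)$ preserves \eqref{local} and this mean. By uniqueness, $\alpha_n=\bar\beta_n$ and $\phi_2=\bar\phi_1$. Thus $\phi_1$ solves \eqref{vekua}. Write $\phi_1=a'e_le^f$ as in Lemma~\ref{lem:similarity}. By \eqref{close}, $\big\|\phi_1/|\phi_1|-e^{-i\tau}\big\|_4\le C\eta$, and hence $\|p-e^{2i\tau}q\|_{4/3}\le C\eta$. It follows that $|l|\le\nu/4+C\eta$ and $\|f\|_4\le C\eta$. For small $\eta$ we conclude that $l=0$ and $\big|a'/|a'|-e^{-i\tau}\big|<1$. So $\phi_1$ is principal and $\bar a'/a'$ has degree two.
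\finishproof

\noindent{\em Proof of Proposition~\ref{prop:analytic}.} For the finitely many $|n|<N$, take the parametrizations of Lemma~\ref{lem:param} and denote by $\alpha_n,\beta_n$ the holomorphic extensions of $\bar\beta_n,\beta_n$. After shrinking $\W$, all $\alpha_n,\beta_n$ are holomorphic on $\W$ with values in $C^1$. By \eqref{speed} and Lemma~\ref{lem:hedberg},
\begin{equation}\label{uniform}
\sup_n\|\beta_n\|_\infty+\sum_n\big(\|\partial_\tau\alpha_n\|_\infty^2+\|\partial_\tau\beta_n\|^2_\infty\big)\le C\qquad\mbox{on }\W .
\end{equation}
Let $u\in\W\cap L^2$, and let $g$ be holomorphic near the convex hull of the $n$-th oval. By Green's formula,
\begin{equation}\label{green}
\int g\,d\mu_n=\frac1{4\pi i}\int_0^{2\pi}g(n+\beta_n)\big(\alpha_n-\alpha_n(0)\big)\,\partial_\tau\beta_n\,d\tau .
\end{equation}
With $g=1$ this extends $I$ to a bounded holomorphic map from $\W$ to $\ell^1$. With $g=(k-n)^2$ it extends the second sum in \eqref{Hstar}. In the first sum we use \eqref{green} in both variables. By \eqref{uniform} and Cauchy's estimates, the $\beta_n$ are Lipschitz near $u_0$, uniformly in $n$. Hence, by Proposition~\ref{prop:ovals}~(iii), on a smaller ball
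\[
|n+\beta_n(\tau)-m-\beta_m(\tau')|\ge|n-m|/4\qquad\forall n\ne m .
\]
The kernel in the first sum is then bounded by $4$. So its terms are holomorphic, and by \eqref{uniform} the sum of their absolute values is bounded. Thus $\HH^*$ is analytic.

For $u_0=0$, \eqref{AB} gives $\beta_n=e^{2i\tau}\hat u_n+O(\|u\|^2)$ in $C^1$. Inserting this into \eqref{green} we get $I_n=|\hat u_n|^2+O(\|u\|^3)$ and $\int(k-n)^2d\mu_n=O(\|u\|^5)$. By Cauchy's formula the Taylor series of \eqref{Hstar} can be computed term by term, and \eqref{quartic} follows.
\finishproof

\section{The spectral curve of a small potential}\label{sec:curve}

Here we describe the complex curve and prove Proposition~\ref{prop:trace}. In this section and the next, $u$ lies in a sufficiently small ball around zero in $H^7$, and $v=\bar u$. Fix a basis $n_1,n_2$ of $\La$, and let $C_j$ be the boundary of the parallelogram $\{x_1n_1+x_2n_2:|x_1|,|x_2|\le j+\frac12\}$. Fix $0<\ep\le\nu/8$ such that $\dist(C_j,\La)\ge4\ep$ for all $j\ge1$.

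For $\kappa=(\alpha,\beta)\in\C^2$ consider on $\T$ the operator
\[
L_\kappa:=\begin{pmatrix}\db+\beta&-u\\-v&\partial+\alpha\end{pmatrix}.
\]
It is Fredholm of index zero. Multiplication by $e_{-n}$ identifies its kernels at $\kappa$ and at $\kappa+(-\bar n,n)$. The {\em spectral curve} $\Sigma$ is the set of $\kappa$ with $\ker L_\kappa\ne0$, taken modulo these shifts. We write $\phi$ for elements of $\ker L_\kappa$ and $\chi$ for solutions of the transposed system
\[
(\db-\beta)\chi_1=-v\chi_2,\qquad(\partial-\alpha)\chi_2=-u\chi_1 .
\]
This is the original system for the potential $-\bar u$ at the point $-\kappa$. Put $D_j:=\av{\chi_j\phi_j}$. Differentiating $L_\kappa\phi=0$ and pairing with $\chi$ gives
\begin{equation}\label{variation}
D_1\,\delta\beta+D_2\,\delta\alpha=\av{\chi_1\phi_2\,\delta u+\chi_2\phi_1\,\delta v}.
\end{equation}

\noindent{\em Sheets:} Let $\dist(\bar\alpha,\La)\ge\ep/2$. Then $\kappa\in\Sigma$ iff $-\beta$ is an eigenvalue of $\db-u(\partial+\alpha)^{-1}v$. This is a small bounded perturbation of the normal operator $\db$. Its spectrum therefore consists of one simple eigenvalue within distance $\ep/4$ of each point of $\La$. Hence this part of $\Sigma$ is the graph $\Sigma^+$ of a function $\beta=\beta^+(\alpha)$ with $|\beta^+|\le\ep/4$.

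To compute $\beta^+$, solve the Riccati equation
\[
(\partial+\alpha)\rho+\rho\,S(u\rho)=v
\]
by contraction in a small ball of the algebra $H^2$. The solution is holomorphic in $\alpha$ and real analytic in $u$, and direct substitution shows that
\[
\beta^+=\av{u\rho},\qquad\phi=e^{\db^{-1}(u\rho)}(1,\rho)\in\ker L_\kappa .
\]
The equation has a formal solution $\sum_{j\ge1}\rho_j\alpha^{-j}$ with $\rho_1=v$, $\rho_2=-\partial v$, and $\rho_3=\partial^2v-vS(uv)$. Since $u\in H^7$, the sum of its first five terms solves the equation up to $O(|\alpha|^{-5})$ in $H^2$. By the contraction property it differs from $\rho$ by $O(|\alpha|^{-5})$. In particular,
\begin{equation}\label{expansion}
\beta^+(\alpha)=\sum_{j=1}^4\frac{\av{u\rho_j}}{\alpha^j}+O(|\alpha|^{-5}),\qquad\av{u\rho_1}=\|u\|^2,\quad2\re\av{u\rho_3}=\HH(u).
\end{equation}
By the symmetry $(\alpha,\beta,\phi_1,\phi_2)\mapsto(\bar\beta,\bar\alpha,\bar\phi_2,\bar\phi_1)$, the part of $\Sigma$ where $\dist(\beta,\La)\ge\ep/2$ is the graph $\Sigma^-$ of $\alpha^-(\beta):=\overline{\beta^+(\bar\beta)}$. The same constructions for the potential $-\bar u$ give $\chi$. We call the resulting $\phi,\chi$ the {\em standard sections}. They satisfy, in $H^2$,
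\begin{equation}\label{infinity}
\begin{array}{lll}
\phi_1,\chi_1=1+O(|\alpha|^{-1}),&\phi_2=v/\alpha+O(|\alpha|^{-2})&\mbox{on }\Sigma^+,\\[1mm]
\phi_2,\chi_2=1+O(|\beta|^{-1}),&\chi_1=v/\beta+O(|\beta|^{-2})&\mbox{on }\Sigma^-.
\end{array}
\end{equation}
On $\Sigma^+$, $\av{\log\phi_1}=0$ and $D_1$ is close to one. On $\Sigma^-$, $\av{\log\phi_2}=0$ and $D_2$ is close to one.

\medskip

\noindent{\em Handles:} The rest of $\Sigma$ is covered by the sets
\[
Y_n:=\{(\bar n+\alpha,\beta)\in\Sigma:|\alpha|,|\beta|\le\ep\},\qquad n\in\La .
\]
After multiplying $\phi_2$ by $e_{-n}$, the equation $L_\kappa\phi=0$ on $Y_n$ becomes \eqref{local}. By Section~\ref{sec:estimates} with $u_0=0$, $Y_n$ is the zero set of $F_n:=\det M$, a function uniformly close to $\alpha\beta$. The boundary of $Y_n$ consists of the circle $|\alpha|=\ep$ on $\Sigma^+$ and the circle $|\beta|=\ep$ on $\Sigma^-$. As $(\bar n+\alpha,\beta)$ is identified with $(\alpha,n+\beta)$, the coordinate of $\Sigma^-$ near the second circle is $k=n+\beta$. We call $u$ {\em regular} if $dF_n\ne0$ on $Y_n$ for all $n$.

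\begin{Lemma}\label{lem:regular}
Regular potentials are dense in the ball. If $u$ is regular, then $\Sigma$ is a smooth Riemann surface, and the kernels of $L_\kappa$ and of its transpose form holomorphic line bundles over it. For nonvanishing local sections $\phi,\chi$, the expression $d\alpha/D_1=-d\beta/D_2$ defines a holomorphic differential.
\end{Lemma}
\noindent{\em Proof.} Being close to $\alpha\beta$, the function $F_n$ has exactly one critical point in the bidisk, and this point is nondegenerate. The critical value is analytic in $u$, and by \eqref{AB} it equals $-|\hat u_n|^2+O(\|u\|^3)$. It is thus nonzero on an open dense set, and Baire's theorem gives the first claim.

If $u$ is regular, then $\Sigma$ is smooth and $M\ne0$ on $Y_n$. Hence all kernels are one-dimensional and form line bundles. By \eqref{variation}, $D_1d\beta+D_2d\alpha=0$ on $\Sigma$. It remains to see that $(D_1,D_2)\ne0$ on $Y_n$. Let $L$ be the operator of system \eqref{local}. For all constant vectors $a$ one has $L(1-T)^{-1}a=Ma$. As $1-T$ is invertible, the constants and the range of $L$ span the whole space. So, for $\chi\ne0$ in the kernel of $L^t$, $\av\chi$ is a nonzero left null vector of $M$. Differentiating the identity in $(\alpha,\beta)$, with $a=\av\phi$ fixed, we get $D_1d\beta+D_2d\alpha=\av\chi^t\,dM\,\av\phi$ as covectors on $\C^2$. The right side is a nonzero multiple of $dF_n$.
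\finishproof

\begin{Lemma}\label{lem:contour}
Let $g$ be holomorphic near the disk $|k-n|\le\ep$. For any integer $l\ge1$,
\[
\frac1{2\pi i}\int_{|k-n|=\ep}g(k)\,\alpha^-(k)^l\,dk=l\int g(k)\,(\bar k-\bar n)^{l-1}\,d\mu_n(k).
\]
\end{Lemma}
\noindent{\em Proof.} By continuity we may assume that $u$ is regular. The kernel $(a_1,a_2)$ of $M$ defines a meromorphic function $c=a_2/a_1$ on $Y_n$. The set $\{|c|=1\}$ is the loop $\kappa_n(S^1)$, and $c$ is a local coordinate along it. By \eqref{matrix}, $|c|<1$ on the circle $|\alpha|=\ep$ and $|c|>1$ on the circle $|\beta|=\ep$. By Stokes' theorem on $\{|c|\ge1\}$, the form $g(n+\beta)\alpha^ld\beta$ has the same integral over the second circle as over the loop $\kappa_n$. By Lemma~\ref{lem:identify}, $\alpha=\bar\beta$ on this loop, and $n+\beta$ has the winding numbers of the $n$-th oval. Green's formula completes the proof.
\finishproof

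\noindent{\em Proof of Proposition~\ref{prop:trace}.} By Lemma~\ref{lem:contour} and complex conjugation,
\begin{equation}\label{action}
I_n=\frac1{2\pi i}\int_{|k-n|=\ep}\alpha^-\,dk=\frac1{2\pi i}\int_{|\alpha-\bar n|=\ep}\beta^+\,d\alpha .
\end{equation}
By \eqref{expansion}, $I_n=O(|n|^{-5})$. Since $|I_n|$ is the total variation of $\mu_n$, all sums below converge absolutely. Integrate $\alpha^-$ and $k^2\alpha^-$ over $C_j$ and let $j\to\infty$. By Lemma~\ref{lem:contour} and \eqref{expansion},
\begin{equation}\label{moments}
\sum_nI_n=\|u\|^2,\qquad\HH=2\re\sum_n\int\bar k^2\,d\mu_n .
\end{equation}
In the same way, Cauchy's formula gives $\alpha^-=\sum_mh_m$, where $h_m(k):=\int(k-k')^{-1}d\mu_m(k')$. The function $h_n$ is holomorphic for $|k-n|\ge\ep$ and vanishes at infinity, whereas the other $h_m$ are holomorphic for $|k-n|\le\ep$. Therefore Lemma~\ref{lem:contour} with $l=2$ yields
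\[
\int(\bar k-\bar n)\,d\mu_n=\frac1{2\pi i}\int_{|k-n|=\ep}h_n\sum_{m\ne n}h_m\,dk=\sum_{m\ne n}\iint\frac{d\mu_n(k)\,d\mu_m(k')}{k-k'} .
\]
Multiply by $2\bar n$ and sum over $n$. As the double integral is antisymmetric in $(n,m)$, the result is the first sum in \eqref{Hstar}. Inserting $\bar k^2=\bar n^2+2\bar n(\bar k-\bar n)+(\bar k-\bar n)^2$ into \eqref{moments}, we obtain \eqref{normalform}.
\finishproof

\section{Proof of Proposition~\ref{prop:period}}\label{sec:period}

By Lemma~\ref{lem:reg} and Proposition~\ref{prop:analytic}, $X_{I_m}$ is an analytic vector field on $H^7$ that vanishes at zero. A trajectory starting sufficiently close to zero thus stays in the ball of Section~\ref{sec:curve} for $0\le t\le2\pi$.

For $r\in\{2\ep,3\ep\}$ let $\gamma_r$ be the circle $|\alpha-\bar m|=r$ on $\Sigma^+$. A prime will denote evaluation at a point $\kappa'\in\Sigma^+$. By \eqref{action} and \eqref{variation}, for either value of $r$ the trajectory satisfies
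\begin{equation}\label{field}
\dot u=\frac1{2\pi}\int_{\gamma_r}\phi_1'\chi_2'\,\frac{d\alpha'}{D_1'},\qquad
\dot v=-\frac1{2\pi}\int_{\gamma_r}\phi_2'\chi_1'\,\frac{d\alpha'}{D_1'} .
\end{equation}

\begin{Lemma}\label{lem:darboux}
For $\kappa\in\Sigma\setminus\gamma_r$ there is a linear map $\B_r:\ker L_\kappa\to H^2\times H^2$, taking holomorphic sections to holomorphic functions of $\kappa$, with the following properties.
\begin{itemize}
\item[(i)] $L_\kappa\B_r\phi=(\dot u\phi_2,\dot v\phi_1)$.
\item[(ii)] $\B_{3\ep}\phi-\B_{2\ep}\phi$ equals $i\phi$ on the annulus between $\gamma_{2\ep}$ and $\gamma_{3\ep}$, and vanishes outside its closure.
\item[(iii)] For the standard sections, $\B_r\phi\to0$ as $j\to\infty$ on the curves $\{\bar\alpha\in C_j\}\subseteq\Sigma^+$ and $\{\beta\in C_j\}\subseteq\Sigma^-$, uniformly on these curves and in $t$.
\end{itemize}
\end{Lemma}
\noindent{\em Proof.} Let $\phi\in\ker L_\kappa$, and let $\kappa'\ne\kappa$ in $\Sigma$. Consider on $\T$ the system
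\begin{equation}\label{primitive}
(\partial+\alpha-\alpha')w=-\chi_1'\phi_1,\qquad(\db+\beta-\beta')w=\chi_2'\phi_2 .
\end{equation}
The equations for $\phi$ and $\chi'$ give the compatibility condition
\[
(\db+\beta-\beta')(\chi_1'\phi_1)+(\partial+\alpha-\alpha')(\chi_2'\phi_2)=0 .
\]
The symbols $\alpha-\alpha'-\bar l$ and $\beta-\beta'+l$ do not both vanish for any $l\in\La$. Hence \eqref{primitive} has a unique solution. Locally, the first equation determines all Fourier coefficients of $w$ but at most one, and the second determines the remaining one. So $w$ is holomorphic in $(\kappa,\kappa')$. Put
\[
\B_r\phi:=\frac1{2\pi}\int_{\gamma_r}w\,\phi'\,\frac{d\alpha'}{D_1'} .
\]
This definition is compatible with the shifts of $\kappa$. Since $L_\kappa(w\phi')=(\phi_1'\chi_2'\phi_2,\,-\phi_2'\chi_1'\phi_1)$, statement (i) follows from \eqref{field}.

As a function of $\kappa'\in\Sigma^+$, the integrand is singular only at $\kappa'=\kappa$. There $w-\av{\chi_1'\phi_1}/(\alpha'-\alpha)$ is holomorphic, so the residue is $\phi$. This proves (ii).

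For $\bar\alpha\in C_j$ and $\kappa'\in\gamma_r$, the operators $(\partial+\alpha-\alpha')^{-1}$ are bounded on $H^2$ by $1/\ep$ and tend to zero strongly as $j\to\infty$. The functions $\chi_1'$ range over a compact set, and $\phi_1\to1$ by \eqref{infinity}. Hence $w\to0$ by the first equation in \eqref{primitive}. On $\Sigma^-$ the second equation gives the same conclusion.
\finishproof

\noindent{\em Proof of Proposition~\ref{prop:period}.} Pairing Lemma~\ref{lem:darboux}~(i) with $\chi$ shows that the right side of \eqref{variation} vanishes along the trajectory. Hence the function $\beta^+$ does not depend on $t$. By \eqref{expansion} and \eqref{action}, $\HH$ and all $I_n$ are conserved.

To prove that $u(2\pi)=u(0)$ we may assume, by density, that $u(0)$ is regular. The boundary of $Y_n$ lies on the sheets and so does not depend on $t$. By the maximum principle, the function $F_n$ at any one time vanishes on the set $Y_n$ at any other time. Thus $\Sigma$ does not depend on $t$. A critical point of $F_n$ on $Y_n$ would be a node of $\Sigma$, so $u(t)$ is regular for all $t$. Let $\mathcal E_t$ be the line bundle $\ker L_\kappa$ over $\Sigma$ at time $t$.

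Let $\phi(t,\kappa)$ be a nonvanishing local section of $\mathcal E_t$, holomorphic in $\kappa$ and $C^1$ in $t$. By Lemma~\ref{lem:darboux}~(i), $\dot\phi-\B_r\phi\in\ker L_\kappa$. Hence
\[
\dot\phi-\B_r\phi=\lambda\phi
\]
with a scalar $\lambda$ that is holomorphic in $\kappa$. The section $\phi\exp(-\int\lambda\,dt)$ is annihilated by $\partial_t-\B_r$. Transport along such sections defines holomorphic isomorphisms $G_r(t):\mathcal E_0\to\mathcal E_t$ over $\Sigma\setminus\gamma_r$. By Lemma~\ref{lem:darboux}~(ii), $G_{3\ep}(t)=e^{it}G_{2\ep}(t)$ on the annulus, and $G_{3\ep}(t)=G_{2\ep}(t)$ outside it. At $t=2\pi$ the two maps therefore fit together to a holomorphic isomorphism
\[
G:\mathcal E_0\to\mathcal E_{2\pi}\qquad\mbox{over all of }\Sigma .
\]
For the standard sections, $\lambda=-\av{(\B_r\phi)_1/\phi_1}$ on $\Sigma^+$ and $\lambda=-\av{(\B_r\phi)_2/\phi_2}$ on $\Sigma^-$. So on the curves of Lemma~\ref{lem:darboux}~(iii),
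\begin{equation}\label{normalized}
G\phi(0)=(1+o(1))\,\phi(2\pi)\qquad\mbox{as }j\to\infty .
\end{equation}
Now fix $z\in\T$, take local sections $\phi,\chi$ at time zero, and put
\[
\omega:=(G\phi)_2(z)\,\chi_1(z)\,\frac{d\alpha}{D_1}=-(G\phi)_2(z)\,\chi_1(z)\,\frac{d\beta}{D_2}.
\]
This form depends neither on the sections nor on the representative of $\kappa$. By Lemma~\ref{lem:regular} it is a holomorphic differential on $\Sigma$. The two curves $\{\bar\alpha\in C_j\}$ and $\{\beta\in C_j\}$, oriented counterclockwise in $\alpha$ and in $\beta$, bound a compact part of $\Sigma$. By \eqref{infinity} and \eqref{normalized}, on these curves
\[
\omega=\big(v(2\pi,z)+o(1)\big)\frac{d\alpha}\alpha\qquad\mbox{and}\qquad\omega=-\big(v(0,z)+o(1)\big)\frac{d\beta}\beta ,
\]
respectively. Applying Stokes' theorem and letting $j\to\infty$, we get $v(2\pi,z)=v(0,z)$.
\finishproof

\section{Proof of Theorem~\ref{th:flow}}\label{sec:flow}

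Let $K:=\HH^*\circ\Phi^{-1}$. We first show that it contributes a bounded sequence to the frequencies.

\begin{Lemma}\label{lem:freq}
There is a real analytic map $\omega^*:\ell^2\to\ell^\infty(\La,\R)$, depending only on the actions, such that $\partial K/\partial\bar\zeta_n=\omega_n^*\zeta_n$ for all $n$.
\end{Lemma}
\noindent{\em Proof.} Near a given point, extend $K$ to a bounded holomorphic function of $(\zeta,\tilde\zeta)\in\ell^2\times\ell^2$, where $\tilde\zeta$ stands for $\bar\zeta$. Rotation invariance gives $\zeta_n\partial_{\zeta_n}K=\tilde\zeta_n\partial_{\tilde\zeta_n}K$. Hence $\partial_{\tilde\zeta_n}K$ vanishes where $\zeta_n=0$, and $\omega_n^*:=\zeta_n^{-1}\partial_{\tilde\zeta_n}K$ is holomorphic. At real points it is real and rotation invariant. By Cauchy's estimates, $\partial_{\tilde\zeta_n}K$ is bounded and Lipschitz on a smaller ball, uniformly in $n$. We use the first property where $|\zeta_n|$ is bounded below and the second where it is small. This shows that $\omega^*$ is locally bounded in $\ell^\infty$, and therefore analytic.
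\finishproof

\noindent{\em Proof of Theorem~\ref{th:flow}.} For $u\in L^2$ and $\zeta=\Phi(u)$ define
\begin{equation}\label{solution}
U_t(u):=\Phi^{-1}(\zeta(t)),\qquad\zeta_n(t):=e^{it(2\re n^2+\omega_n^*(\zeta))}\zeta_n .
\end{equation}
By Lemma~\ref{lem:freq} and dominated convergence, $\zeta\mapsto\zeta(t)$ is a continuous flow on every $\h^s$, $s\ge0$, and it is analytic for fixed $t$. It is symplectic, being the composition of a unitary map with the Hamiltonian flow of $K$. The curve $\zeta(t)$ is a uniform limit in $\h^s$ of trigonometric polynomials in $t$, and so it is almost periodic. It lies in a compact set, on which $\Phi^{-1}$ is uniformly continuous. By Theorem~\ref{th:main}, all these properties pass to $U_t$ on $H^s$.

If $u$ is smooth, then $\zeta(t)$ is a $C^1$ curve in every $\h^s$, and by \eqref{normalform} it solves Hamilton's equations for $\HH\circ\Phi^{-1}$. As $\Phi$ is symplectic, $U_t(u)$ is a smooth solution of \eqref{DS}. It is the only one, because the nonlinearity is locally Lipschitz on $H^2$. The extension to $H^s$ is unique by density. For $s\ge1/3$ the nonlinearity is continuous from $H^s\subseteq L^3$ to $L^1$, so \eqref{DS} passes to the limit in the sense of distributions.

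It remains to treat $s<0$. By \eqref{quartic},
\[
\omega_0^*(\zeta)=4\sum_{m\ne0}\re(\bar m/m)\,|\zeta_m|^2+O(\|\zeta\|^3).
\]
Choose $m\in\La$ with $b:=4\re(\bar m/m)\ne0$. For integers $j\ge1$ let $w_j(t):=U_t\big((1+e_{-m})/j\big)$. By scaling, $u_j(t,z):=j\,w_j(j^2t,jz)$ is the solution of \eqref{DS} with initial data $1+e_{-jm}$. These data converge in $H^s$ to the stationary solution $1$. On the other hand, $\Phi$ and $\Phi^{-1}$ differ from the Fourier transform and its inverse by quadratic terms. Hence \eqref{solution} gives
\[
\av{u_j(t)}=j\av{w_j(j^2t)}\to e^{ibt}\qquad\mbox{as }j\to\infty .
\]
Thus $U_t$ is discontinuous at $1$ in the topology of $H^s$ whenever $bt\notin2\pi\Z$.
\finishproof

\end{document}
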